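\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Polynomial presentation of exclusion processes]{$K$-theoretic presentation of multispecies exclusion processes in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb{C}}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\ee{\mathbf{e}}
\def\one{\mathbf{1}}
\def\mm{\mathfrak{m}}
\def\sgn{\mathop{\mathrm{sgn}}\nolimits}
\def\Res{\mathop{\mathrm{Res}}\nolimits}
\def\ev#1{\langle #1\rangle}

\begin{document}

\begin{abstract}
We show that the generator of the multispecies exclusion process attached to any affine Weyl group can be presented as multiplication by one variable of a polynomial ring. In the totally asymmetric case, this ring is the $K$-homology of the affine Grassmannian and the states are its Schubert classes. The presentation gives the complete spectrum, with multiplicities, from as many polynomial equations as the rank. By constructing a duality, we also obtain a contour integral for every transition probability of the totally asymmetric process, and the joint law of all currents at finite time for arbitrary asymmetry. The results cover the ring, the segment with four arbitrary boundary rates, and the exceptional types.
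\end{abstract}

\maketitle

\section{Introduction}

Grothendieck polynomials represent the Schubert classes in the $K$-theory of a Grassmannian. Motegi--Sakai~\cite{MS} found that they are also the eigenfunctions of the totally asymmetric simple exclusion process (TASEP) on a ring. Gorbounov--Korff~\cite{GK} related the underlying five-vertex model to quantum $K$-theory.

For the Lagrangian Grassmannian, the Schubert classes are the $K$-theoretic $Q$-functions of Ikeda--Naruse~\cite{IN}. Iwao~\cite{Iwao} wrote them in terms of neutral fermions and constructed their dual space $g\Gamma$. He pointed to the link with TASEP in type $A$, and expressed the hope of finding a structure common to the various $K$-theoretic symmetric functions.

The purpose of this paper is to establish the link between $K$-theory and exclusion processes for every root system, and to solve the processes by means of it. We work on the dual side, that is, in $K$-homology.

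The processes in question are the reduced random walks on alcoves introduced by Lam~\cite{Lam}, weighted by the dual Kac labels, together with their partially asymmetric versions. Type $A$ gives the multispecies ASEP on a ring. Type $C$ gives the multispecies ASEP on a segment, where we allow arbitrary boundary rates. All particles have different species, so processes with fewer species arise as projections.

Let $r$ be the rank, and let $L(q)$ be the generator with one counting parameter for each of the $r$ currents. We construct explicit polynomials $\sigma_1,\dots,\sigma_r$ in $y=(y_1,\dots,y_r)$ and explicit Laurent polynomials $p_1,\dots,p_r$ in $q$. The main theorem (Theorem~\ref{thm:main}) states that, for every $q$ and every asymmetry,
\begin{equation}\label{eq:intro1}
\det(\Lambda-L(q))=\prod_{y\,:\,\sigma(y)=p(q)}(\Lambda-y_1).
\end{equation}
Thus $\sigma(y)=p(q)$ is a system of Bethe equations with no missing and no spurious solutions.

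We then turn to the dynamics at a finite time $\tau$. In the totally asymmetric case, every alcove $A$ has a Schubert class $\Psi_A(y)$. The probability of passing from $A$ to $B$ is
\begin{equation}\label{eq:intro2}
\pm\,\mathrm{const}\cdot\int_{|\sigma_1|=\dots=|\sigma_r|=1}
e^{\tau y_1}\,\Psi_A(y)\,\Psi_{-B}(y^\dagger)\,dy_1\cdots dy_r,
\end{equation}
where $y\mapsto y^\dagger$ is an explicit affine involution (Theorem~\ref{thm:TASEP}). For arbitrary asymmetry, we express the joint generating function of all currents, from a Mallows initial state, as a sum over the same Bethe roots (Theorem~\ref{thm:ASEP}). We do not obtain a formula like \eqref{eq:intro2} for individual states in the partially asymmetric case, and we do not study scaling limits.

Let us compare this with earlier work. For one species, finite-time formulas are available on a ring \cite{BL,LSW} and, recently, for TASEP on a segment \cite{openKPZ}. On the line, one-species kernels were expressed through $K$-theoretic functions in \cite{IMS}. For several species in finite volume, much is known about the stationary state \cite{CGW,CGGW,Lam,MV}. The spectrum has been studied by the Bethe ansatz on a ring \cite{AKSS} and on a segment \cite{CN,dGE}. In type $A$, our equations are a confluent form of the known relation between spin chains and Ruijsenaars--Schneider matrices \cite{GaKo}, and completeness for rational spin chains is proved in \cite{MTV}. To our knowledge, \eqref{eq:intro1} is new outside type $A$, and the multispecies finite-time formulas are new in every type.

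Several of our tools have known sources. The operators are twists of the polynomial representation of the double affine Hecke algebra with shift parameter $1$ (see \cite{Mac,Ob}). The cancellation in Proposition~\ref{prop:eigen} extends the one by which stationary states are derived from exchange relations \cite{CGW,CGGW}. In the totally asymmetric case it reflects the commutative subalgebra of Peterson and Lam--Schilling--Shimozono~\cite{LSS}. The factorization of Schubert classes by translations, which reappears in Proposition~\ref{prop:free}, is known from the $K$-theoretic Peterson isomorphism \cite{IIM,Kato}.

The paper has two parts. Sections~\ref{sec:process}--\ref{sec:main} concern the spectrum. Section~\ref{sec:process} defines the processes, and Section~\ref{sec:operators} introduces the twisted operators and their expectation values. Section~\ref{sec:space} constructs $\Psi_A$, $\sigma_i$ and $p_i$, and Section~\ref{sec:main} proves the main theorem.

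Sections~\ref{sec:dual}--\ref{sec:formulas} concern duality. We define the dual variables $y^\dagger$ in Section~\ref{sec:dual} and a bilinear form in Section~\ref{sec:form}. The two finite-time formulas follow in Section~\ref{sec:formulas}. At the end, Section~\ref{sec:examples} gives determinantal formulas for the ring and explains how $g\Gamma$ appears for the segment.

\section{Exclusion processes on alcoves}\label{sec:process}

\subsection{Review of alcoves}\label{sec:alcoves}

Let $\Phi\subset V^*$ be an irreducible reduced root system of rank $r$. We write $\alpha_1,\dots,\alpha_r$ for its simple roots, $\theta$ for its highest root, $Q^\vee\subset V$ for its coroot lattice, $W$ for its Weyl group, and $w_0$ for the longest element. Put $\alpha_0=-\theta$ and $a_0=1$, and define $a_i$ by $\theta^\vee=\sum_{i\geq1}a_i\alpha_i^\vee$.

The hyperplanes $\alpha=k$ ($\alpha\in\Phi$, $k\in\mathbb{Z}$) cut $V$ into alcoves. Let $A_0=\{\alpha_1,\dots,\alpha_r>0,\ \theta<1\}$, and let $s_0,\dots,s_r$ be the reflections in its walls. They generate a group acting simply transitively on alcoves, so each wall of an alcove has a type $i\in\{0,\dots,r\}$. Let $\ell(A)$ be the number of hyperplanes separating $A$ from $A_0$, and put $\sgn(A)=(-1)^{\ell(A)}$.

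We fix a lattice $X\subset V$, rates $\kappa_i>0$ and asymmetries $t_i\geq0$ in one of two ways.
\begin{itemize}
\item[(E)] $\Phi$ is arbitrary, $X$ is the coweight lattice, and $\kappa_i=a_i$, $t_i=t$ for all $i$.
\item[(C)] $\Phi=C_r$ with $r\geq2$, and $X=Q^\vee$. We take $\kappa_i=1$ and $t_i=t$ for $0<i<r$, while $\kappa_0,\kappa_r,t_0,t_r$ are arbitrary. Here all $a_i$ equal $1$.
\end{itemize}
In both cases the dominant elements of $X$ form a free monoid with generators $\omega_1,\dots,\omega_r$. Put $\rho=\sum_i\omega_i$. The \emph{box} $\{\sum_i x_i\omega_i\mid 0<x_i<1\}$ consists of $N=|W|/[X:Q^\vee]$ alcoves. We use the following elementary facts.
\begin{itemize}
\item[(A1)] Every alcove is uniquely $B+\lambda$ with $B$ in the box and $\lambda\in X$. It is dominant if and only if $\lambda$ is. For dominant $A$ and $\lambda$, we have $\ell(A+\lambda)=\ell(A)+\sum_{\alpha>0}\alpha(\lambda)$.
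\item[(A2)] The alcove $B_*=\rho-A_0$ is the unique longest one in the box, and $\ell(B_*)=\sum_{\alpha>0}(\alpha(\rho)-1)$. No other alcove of the box has a vertex in $X$ with trivial stabilizer in $W$.
\item[(A3)] We have $\sgn(A+\lambda)=\varepsilon(\lambda)\sgn(A)$, where $\varepsilon(\lambda)=(-1)^{\sum_{\alpha>0}\alpha(\lambda)}$. The character $\varepsilon$ is trivial on $Q^\vee$.
\end{itemize}

\subsection{Definition of the process}

A crossing of the hyperplane $\alpha=k$, with $\alpha>0$, is \emph{positive} if $\alpha$ increases. The process $(A_\tau)_{\tau\geq0}$ crosses a wall of type $i$ at rate $\kappa_i$ if the crossing is positive, and at rate $\kappa_it_i$ otherwise. It is \emph{totally asymmetric} if all $t_i$ vanish.

Let $k(A,B)$ be the jump rate from $A$ to $B$. Translations by $X$ and the map $x\mapsto-x$ permute the types by automorphisms of the affine Dynkin diagram, which are trivial in case (C). Hence, for $\lambda\in X$,
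\begin{equation}\label{eq:rates}
\begin{gathered}
k(A+\lambda,B+\lambda)=k(A,B)=k(\lambda-B,\lambda-A),\\
\sum_B\bigl(k(A,B)+k(B,A)\bigr)=c:=\sum_{i=0}^r\kappa_i(1+t_i).
\end{gathered}
\end{equation}

Let $\cA$ be the complex vector space with the alcoves as a basis, and define
\[
LA=\sum_Bk(A,B)(B-A).
\]
The law at time $\tau$ of the process started at $A$ is $e^{\tau L}A$. The rule $q^\lambda A=A+\lambda$ makes $\cA$ a free module of rank $N$ over $\CC[X]=\bigoplus_\lambda\CC q^\lambda$, and $L$ is $\CC[X]$-linear. Specializing at $q\in\mathrm{Hom}(X,\CC^\times)$ gives an $N\times N$ matrix $L(q)$.

Each alcove is uniquely $J+wA_0$ with $w\in W$ and $J\in Q^\vee$. We call $w$ the \emph{configuration} and $J$ the \emph{current}. The generator on configurations, twisted by a character of $Q^\vee$, is the direct sum of the $L(q)$ over the extensions $q$ of that character to $X$.

\begin{example}
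In type $A_{n-1}$, a configuration places the labels $1,\dots,n$ on a ring of $n$ sites. Two neighbouring labels are exchanged at rate $1$ if they are in decreasing order, and at rate $t$ otherwise. The current records the net number of passages of each label through one fixed bond.

In case (C), a configuration is a signed permutation on a segment of $r$ sites, with the same rule in the bulk. The label at the first site changes sign at rates $\kappa_0$ and $\kappa_0t_0$, according to its sign. The label at the last site does so at rates $\kappa_r$ and $\kappa_rt_r$. Keeping only the signs gives the usual open ASEP with five parameters.
\end{example}

\section{Twisted operators and expectation values}\label{sec:operators}

\subsection{Definition of the operators $T_i$}

Let $\widetilde W=X\rtimes W$, let $\gamma_\lambda$ be the translation by $\lambda$, and let $\Pi$ be the stabilizer of $A_0$. The affine Hecke algebra $\cH$ is generated by $\Pi$ and $T_0,\dots,T_r$. Its relations are the braid relations and
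\[
(T_i-1)(T_i+t_i)=0,\qquad \pi T_i\pi^{-1}=T_{\pi(i)}\quad(\pi\in\Pi).
\]
It has the usual basis $T_u$ ($u\in\widetilde W$). We also write $L$ for the element $\sum_i\kappa_i(T_i-1)$, which commutes with $\Pi$.

Choose basic $W$-invariant homogeneous polynomials $P_1,\dots,P_r$ on $V$, of degrees $d_j+1$. Then $\sum_jd_j=|\Phi^+|$. We take $P_1$ to be the quadratic one, normalized by $\partial_{\theta^\vee}P_1=\theta$. Here $\partial_\lambda$ denotes the derivative in the direction $\lambda$.

Let $\cO$ be the ring of formal power series on $V$ with coefficients in $\CC[y]=\CC[y_1,\dots,y_r]$. Let $I\subset\cO$ be the set of $W$-invariant series without constant term. Any $F\in I$, called the \emph{twist}, gives an action of $\widetilde W$ on $\cO$:
\[
(\gamma_\lambda w)f=e^{-\partial_\lambda F}\cdot w(f).
\]
In particular $s_0f=e^{-\partial_{\theta^\vee}F}s_\theta(f)$. Since $\partial_{\theta^\vee}F$ vanishes on $\theta=0$, the series $s_if-f$ is divisible by $\alpha_i$ for every $i\geq0$.

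Put $h=1-t$ and
\begin{equation}\label{eq:g}
g_i(z)=\frac{e^{hz/2}+t_i}{e^{hz/2}+1}+\frac{a_i}{\kappa_i}\cdot\frac{h}{e^{hz/2}-e^{-hz/2}}
=\frac{a_i}{\kappa_iz}+\frac{1+t_i}{2}+O(z).
\end{equation}
The coefficients of this Laurent series are polynomials in $t$ and $t_i$, so $t=1$ is allowed. When $\kappa_i=a_i$ and $t_i=t$, it equals $g(z)=(e^{hz}-t)/(e^{hz}-1)$. We define operators on $\cO$ by
\begin{equation}\label{eq:T}
T_if=f+g_i(\alpha_i)(s_if-f),\qquad 0\leq i\leq r.
\end{equation}

\begin{lemma}
The operators \eqref{eq:T} and the action of $\Pi$ define a representation of $\cH$ on $\cO$. It commutes with multiplication by $W$-invariant series.
\end{lemma}
\begin{proof}
The quadratic relation follows from $g_i(z)+g_i(-z)=1+t_i$. The relations involving $\Pi$ and the last assertion are immediate.

If $s_i$ and $s_j$ generate a finite group, they fix a point $v\in V$. An element of that group with linear part $w$ is $\gamma_{v-wv}w$, and it acts as $e^{-\partial_vF}\circ w\circ e^{\partial_vF}$. So the braid relation reduces to the case $F=0$. For generic parameters, after rescaling $V$ by $h$, we then have the Demazure--Lusztig operators of the rank two system with simple roots $\alpha_i,\alpha_j$. In case (C) they are Noumi's operators, because
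\[
g_i(z)=\frac{(Z+t_i)(Z-1)+hZ/\kappa_i}{Z^2-1},\qquad Z=e^{hz/2},\quad i=0,r.
\]
These operators satisfy the braid relations \cite[\S4.3]{Mac}. The relations are polynomial in the asymmetries, so they hold for all values.
\end{proof}

\subsection{Expectation values}

The \emph{expectation value} $\ev f\in\CC[y]$ of $f\in\cO$ is its constant term. Clearly $\ev{\pi f}=\ev f$ for $\pi\in\Pi$.

\begin{lemma}\label{lem:mod}
For $T\in\cH$, the value $\ev{Tf}$ depends only on the class of $F$ modulo $I^2$.
\end{lemma}
\begin{proof}
If $G\in I^2$, the Leibniz rule gives $\partial_\lambda G\in I\cO$ and $\partial_{\theta^\vee}G\in\theta I\cO$. Adding $G$ to $F$ therefore changes each generator of $\cH$ by an operator with image in $I\cO$. This ideal is stable under $\cH$, and its elements have expectation value $0$.
\end{proof}

From now on, unless another twist is named, we take
\[
F=y_1P_1+\dots+y_rP_r.
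\]

\begin{proposition}\label{prop:eigen}
We have $\ev{Lf}=y_1\ev f$ for all $f\in\cO$.
\end{proposition}
\begin{proof}
By \eqref{eq:g}, $\kappa_i\ev{T_if-f}=a_i\ev{(s_if-f)/\alpha_i}$. This equals $-a_i\ev{\partial_{\alpha_i^\vee}f}$ for $i\geq1$, and $y_1\ev f+\ev{\partial_{\theta^\vee}f}$ for $i=0$. The derivatives cancel in the sum, because $\theta^\vee=\sum_{i\geq1}a_i\alpha_i^\vee$.
\end{proof}

\section{The polynomials $\Psi_A$, $\sigma_i$, and $p_i$}\label{sec:space}

\subsection{The basis $\Psi_A$}

For $u\in\widetilde W$, put $A(u)=u^{-1}A_0$. This identifies the alcoves with $\Pi\backslash\widetilde W$, and $A(u\gamma_{-\lambda})=A(u)+\lambda$. The alcove $A(u)$ is dominant exactly when $u$ is shortest in $uW$.

Let $S$ be the $\cH$-module generated by a vector $\one$ with the relations $T_i\one=\one$ for $i\geq1$. It has the basis $T_u\one$, where $A(u)$ is dominant. Define
\[
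\Psi:S\to\CC[y],\qquad \Psi(T\one)=\ev{T\cdot1}.
\]
This map factors through the space of coinvariants $S_\Pi$. For a dominant alcove $A=A(u)$, we set $\Psi_A=\ev{T_u\cdot1}$. We grade $\CC[y]$ by $\deg y_j=d_j$.

\begin{proposition}\label{prop:basis}
The polynomial $\Psi_A$ has degree $\ell(A)$. The top-degree components of the $\Psi_A$ form a basis of $\CC[y]$. Consequently $\Psi:S_\Pi\to\CC[y]$ is an isomorphism, under which $L$ becomes multiplication by $y_1$.
\end{proposition}
\begin{proof}
Give linear functions on $V$ the degree $-1$. Then each $s_i$ preserves degrees, and $\nabla_i=\alpha_i^{-1}(1-s_i)$ raises them by one. Moreover $T_i+(a_i/\kappa_i)\nabla_i$ does not raise degrees. Write $A=A(u)$ with a reduced word $u=s_{i_1}\cdots s_{i_l}$. It follows that $\deg\Psi_A\leq l$, and the component of degree $l$ is a nonzero multiple of
\[
\psi_A=\ev{\nabla_{i_1}\cdots\nabla_{i_l}1}
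=\Bigl\langle\sum_{\epsilon\in\{0,1\}^l}
\frac{\exp(-\partial_{\lambda(\epsilon)}F)}{\prod_{k=1}^l s_{i_1}^{\epsilon_1}\cdots s_{i_k}^{\epsilon_k}(\alpha_{i_k})}\Bigr\rangle .
\]
Here $\lambda(\epsilon)=s_{i_1}^{\epsilon_1}\cdots s_{i_l}^{\epsilon_l}(0)$, and the reflections act on roots through their linear parts.

Let $G$ be the simply connected group with root system $\Phi$, and let $\mathrm{Gr}$ be its affine Grassmannian. The universal $G$-bundle on $\mathbb{P}^1\times\mathrm{Gr}$ has characteristic classes $P_j$. Integrating them over $\mathbb{P}^1$ gives classes $\eta_j\in H^{2d_j}(\mathrm{Gr})$. We use the classical theorem that the $\eta_j$ freely generate $H^*(\mathrm{Gr};\CC)$ \cite{Bott,PS}.

Over the torus-fixed point $\lambda\in Q^\vee$, the equivariant class $P_j$ restricts to $P_j(x+\lambda[\mathrm{pt}])$. Hence $\eta_j$ restricts to $\partial_\lambda P_j$. The displayed sum is thus the localization formula on the Bott--Samelson resolution of the Schubert variety $X_u$ \cite{Kumar}, and
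\[
\psi_A=\pm\int_{X_u}\exp\Bigl(\sum_j\pm y_j\eta_j\Bigr).
\]
The signs depend on conventions, and those in the exponent do not depend on $u$. The classes $[X_u]$ form a basis of homology, and the monomials in the $\eta_j$ form a basis of cohomology. So the $\psi_A$ form a basis of $\CC[y]$. The statement about $L$ is Proposition~\ref{prop:eigen}.
\end{proof}

\begin{remark}\label{rem:K}
In case (E) with $t=0$, we have $T_if=(1+s_i)\bigl(f/(1-e^{\alpha_i})\bigr)$. The same localization, now with the Todd class, identifies $\Psi_A$ with the structure sheaf of $X_u$ under $K_*(\mathrm{Gr})\otimes\CC\cong H_*(\mathrm{Gr};\CC)\cong\CC[y]$. The generator of TASEP is therefore Pontryagin multiplication by $[\mathcal{O}_{X_{s_0}}]-1$. By Kato's theorem \cite{Kato}, it is also a multiplication operator in the localized quantum $K$-theory of $G/B$. We will not need this interpretation in the proofs.
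\end{remark}

\subsection{The polynomials $\sigma_i$}

For $w\in W$, let $t(w)$ be the product of the $t_i$ along a reduced word, and put $W(t)=\sum_wt(w)$. The symmetrizer
\[
\ee=W(t)^{-1}\sum_{w\in W}t(w_0w)T_w
\]
is an idempotent with $T_j\ee=\ee T_j=\ee$ for $j\geq1$. We define
\[
E_i=\ee\,T_{\gamma_{-\omega_i}},\qquad \sigma_i=\ev{E_i\cdot1}\qquad(1\leq i\leq r).
\]
The series $E_i\cdot1$ is fixed by $T_1,\dots,T_r$, so it is $W$-invariant and commutes with $\cH$. Hence
\begin{equation}\label{eq:sigma}
\Psi(TE_i\one)=\sigma_i\Psi(T\one)\qquad(T\in\cH).
\end{equation}

\begin{proposition}\label{prop:free}
For dominant $A$, we have
\[
\sigma_iΨ_A=c_i\Psi_{A+\omega_i}+(\text{terms of lower degree}),\qquad c_i\neq0.
\]
The $\sigma_i$ are algebraically independent, and $\CC[y]$ is a free $\CC[\sigma]$-module with basis $\{\Psi_B\mid B\text{ in the box}\}$. The same holds for their top-degree components. In the totally asymmetric case, $\sigma_i\Psi_A=\Psi_{A+\omega_i}$.
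\end{proposition}
\begin{proof}
Write $E_i\one=\sum_vc_vT_v\one$, where $v$ runs over the shortest coset representatives in $W\gamma_{-\omega_i}W$. The coefficients sum to $1$, since $T_v\one\mapsto1$ is a homomorphism to the trivial module. Invariance under $T_j$ gives $c_v=t_jc_{s_jv}$ whenever $s_jv$ is a longer representative. Every $v$ is joined by such steps to the longest representative $\gamma_{-\omega_i}$. Its coefficient $c_i$ is therefore nonzero. If all $t_j$ vanish, then $c_i=1$ and the other coefficients are zero.

By (A1), $T_uT_{\gamma_{-\omega_i}}=T_{u\gamma_{-\omega_i}}$ when $A(u)$ is dominant. Thus \eqref{eq:sigma} gives the first formula and the last assertion. Freeness follows from (A1) and Proposition~\ref{prop:basis}.
\end{proof}

\subsection{The Laurent polynomials $p_i$}

Let $M$ be Lusztig's periodic module \cite{Lu}. It has a basis $m_u$ ($u\in\widetilde W$), with $\pi m_u=m_{\pi u}$ and
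\[
T_im_u=\begin{cases}
m_{s_iu}, & \text{if the crossing from $A(u)$ to $A(s_iu)$ is positive},\\
(1-t_i)m_u+t_im_{s_iu}, & \text{otherwise}.
\end{cases}
\]
These operators commute with $q^\lambda m_u=m_{u\gamma_{-\lambda}}$. They satisfy the relations of $\cH$, because deep in the dominant chamber they agree with the operators on $S$. We have $M_\Pi=\cA$, and the two meanings of $L$ agree there.

The vector
\[
\mm=W(t)^{-1}\sum_{w\in W}t(w)m_w
\]
is fixed by $T_1,\dots,T_r$. Its image in $\cA$, denoted by the same letter, is the \emph{Mallows distribution} on configurations with current $0$. We have $\ee m_u=q^{u^{-1}(0)}\mm$. So there are Laurent polynomials $p_i$ with
\[
E_i\mm=p_i(q)\,\mm .
\]
They are Macdonald's spherical functions, but we need only their leading terms.

\begin{lemma}\label{lem:p}
The polynomial $p_i$ is a positive multiple of $q^{\omega_i}$ plus a combination of monomials $q^\mu$, where $\omega_i-\mu$ is a nonempty sum of positive coroots. In particular, the $p_i$ are algebraically independent.
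\end{lemma}
\begin{proof}
Let $v$ be the shortest element of $W\gamma_{-\omega_i}W$. Then $E_i\mm=\ee T_v\mm$ and $v^{-1}(0)=\omega_i$. The vector $T_vm_w$ equals $b_wm_{vw}$ plus a combination of $m_{v'w}$ with $v'<v$ in the Bruhat order. Here $b_w\geq0$. Also $b_1=1$, since a minimal gallery from $A_0$ to a dominant alcove has only positive crossings. Each $v'$ belongs to a double coset $W\gamma_{-\nu}W$ with $\nu$ dominant and $\nu<\omega_i$. Applying $\ee$ gives the claim.
\end{proof}

Consider the homomorphism $\Theta:S\to M$ given by $T\one\mapsto T\mm$. By Proposition~\ref{prop:basis}, it induces a map $\Theta:\CC[y]\to\cA$ on coinvariants. This map satisfies
\begin{equation}\label{eq:Theta}
\Theta(1)=\mm,\qquad \Theta(y_1f)=L\,\Theta(f),\qquad \Theta(\sigma_if)=p_i\,\Theta(f).
\end{equation}
In the totally asymmetric case, $\mm=A_0$, $p_i=q^{\omega_i}$, and $\Theta(\Psi_A)=A$ for dominant $A$.

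\begin{remark}\label{rem:generic}
The coefficients of $\Theta$, and those of the expansions in Proposition~\ref{prop:free}, are rational functions of the asymmetries with no poles for $t_i\geq0$. An identity between them that holds for generic asymmetries therefore holds for all.
\end{remark}

\section{Polynomial presentation of the spectrum}\label{sec:main}

We can now state the main theorem.

\begin{theorem}\label{thm:main}
In both cases {\rm(E)} and {\rm(C)}, the following statements hold.
\begin{enumerate}
\item For every $q\in\mathrm{Hom}(X,\CC^\times)$, the system
\begin{equation}\label{eq:Bethe}
\sigma_i(y)=p_i(q),\qquad i=1,\dots,r,
\end{equation}
has exactly $N$ solutions counted with multiplicity, and
\[
\det(\Lambda-L(q))=\prod_{y}(\Lambda-y_1),
\]
where the product runs over these solutions.
\item We have $\CC(y)=\CC(\sigma_1,\dots,\sigma_r,y_1)$. For $q$ in a nonempty Zariski open set, the $N$ solutions are simple and $L(q)$ has simple spectrum.
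\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $Y(\sigma)$ be the matrix of multiplication by $y_1$ in the basis of Proposition~\ref{prop:free}, and let $\chi(\Lambda;\sigma)$ be its characteristic polynomial. By freeness, the algebra $\CC[y]/(\sigma-p(q))$ has dimension $N$ for every $q$. Hence $\chi(\Lambda;p(q))$ is the stated product.

Let $K(q)$ be the matrix expressing the vectors $\Theta(\Psi_B)$, for $B$ in the box, in terms of the alcoves of the box. By \eqref{eq:Theta},
\[
K(q)\,Y(p(q))=L(q)\,K(q).
\]
In the totally asymmetric case $K$ is the identity matrix. So $K(q)$ is invertible for generic $q$ and generic asymmetries, and there $\chi(\Lambda;p(q))=\det(\Lambda-L(q))$. By Remark~\ref{rem:generic}, this equality always holds.

(2) Since $\CC(y)$ is a field, $\chi$ is a power of the minimal polynomial of $y_1$ over $\CC(\sigma)$. The Markov chain with generator $L(1)$ is irreducible. Indeed, positive crossings around a vertex in $X$ lead from any alcove to a translate of $A_0$, and positive crossings lead from $A_0$ to any alcove of the box. Therefore $0$ is a simple root of $\chi(\Lambda;p(1))$, and $\chi$ must be the minimal polynomial itself. This proves the first assertion. The discriminant of $\chi$ is nonzero, and by Lemma~\ref{lem:p} it remains nonzero after the substitution $\sigma=p(q)$.
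\end{proof}

The next corollary extends the parametric formula of Derrida--Lebowitz~\cite{DL} to all species and all types.

\begin{corollary}
The map $\sigma$ is locally invertible at $y=0$. For positive $q$ near $1$, the current $J_\tau$ satisfies
\[
\lim_{\tau\to\infty}\frac1\tau\log\mathbb{E}\bigl[q^{J_\tau}\bigr]=y_1,
\]
where $y$ is the solution of \eqref{eq:Bethe} near $0$.
\end{corollary}
\begin{proof}
We have $\sigma_i(0)=1=p_i(1)$. The solution $y=0$ is simple, because $0$ is a simple eigenvalue of $L(1)$. The limit is the Perron--Frobenius eigenvalue of $L(q)$, which is the unique eigenvalue near $0$.
\end{proof}

\section{The dual variables $y^\dagger$}\label{sec:dual}

To pass from the spectrum to transition probabilities, we need a dual basis. It will be obtained by a change of the twist.

Consider the odd power series $\phi_i(z)=\log\bigl(-g_i(z)/g_i(-z)\bigr)$, and let $\phi$ be the corresponding series for $g$. For a root $\alpha$, put $\phi_\alpha=\phi$, except that $\phi_\alpha=(\phi_0+\phi_r)/2$ for the long roots in case (C). Define $F_0\in I$ and constants $y_j^0$ by
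\[
F_0=\sum_{\alpha>0}\int_0^{\alpha}\phi_\alpha(z)\,dz\ \equiv\ \sum_jy_j^0P_j \pmod{I^2}.
\]
The \emph{dual variables} are
\[
y_j^\dagger=(-1)^{d_j}y_j-y_j^0 .
\]
They are the coordinates of the twist $-F(-x)-F_0(x)$ modulo $I^2$. Since $F_0$ is even, $y\mapsto y^\dagger$ is an involution. We write $f^\dagger(y)=f(y^\dagger)$.

For example, in case (E) with $t=0$ we have $\phi(z)=z$. Then $y_1^0$ is the dual Coxeter number $h^\vee=\sum_ia_i$, and the other $y_j^0$ vanish.

\begin{proposition}\label{prop:dagger}
We have $y_1^\dagger=-y_1-c$ and $\sigma_i^\dagger=\varepsilon(\omega_i)\sigma_i$.
\end{proposition}
\begin{proof}
Comparing quadratic terms at $\theta^\vee$ gives $2y_1^0=\sum_{\alpha>0}\alpha(\theta^\vee)^2\phi_\alpha'(0)$. We have $\phi_i'(0)=(1+t_i)\kappa_i/a_i$. There are $2h^\vee-4$ roots with $\alpha(\theta^\vee)=1$, and in case (C) they are all short. It follows that $y_1^0=c$.

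For the second identity, put $g_\alpha=g_i$ when $\alpha\in W\alpha_i$ and $i\geq1$. Define
\[
\mu=\prod_{\alpha>0}g_\alpha(-\alpha),\qquad \{f,f'\}=\sum_{w\in W}w(ff'\mu),
\]
with values in the fraction field of $\cO$. For a function $b$ and $w\in W$, the adjoint of the operator $b\circ w$ is $\mu^{-1}\circ w^{-1}\circ b\mu$. We mark by a prime the operators for the twist $F'=-F-F_0$, and compute the adjoints of the generators of $\cH$.

For $i\geq1$, the product $g_i(\alpha_i)\mu$ is $s_i$-invariant. So $T_i$ is self-adjoint, and hence so is $\ee$.

For $i=0$, the reflection $s_\theta$ inverts exactly the positive roots with $\alpha(\theta^\vee)>0$, and their number is odd. Therefore
\[
\frac{g_0(\theta)}{g_0(-\theta)}\cdot\frac{s_\theta\mu}{\mu}
=\frac{g_0(\theta)}{g_0(-\theta)}\prod_{\alpha(\theta^\vee)>0}\frac{g_\alpha(\alpha)}{g_\alpha(-\alpha)}
=e^{\partial_{\theta^\vee}F_0}.
\]
So the adjoint of $g_0(-\theta)e^{-\partial_{\theta^\vee}F}s_\theta$ is $g_0(-\theta)e^{-\partial_{\theta^\vee}F'}s_\theta$. Thus the adjoint of $T_0$ is $T_0'$.

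Finally, let $\pi=\gamma_\lambda w\in\Pi$ in case (E). Then $\lambda$ is zero or minuscule, and $wA_0=A_0-\lambda$. Hence
\[
\frac{\mu}{w\mu}=\prod_{\alpha(\lambda)=1}\frac{g(-\alpha)}{g(\alpha)}=\varepsilon(\lambda)e^{-\partial_\lambda F_0}.
\]
So the adjoint of $\pi$ is $\varepsilon(\lambda)(\pi')^{-1}$.

Combining the three cases, the adjoint of $T_{\gamma_{-\omega_i}}$ is $\varepsilon(\omega_i)T'_{\gamma_{\omega_i}}$. Define $i^*$ by $\omega_{i^*}=-w_0\omega_i$. Then $\gamma_{\omega_i}$ and $\gamma_{-\omega_{i^*}}$ lie in the same double coset of $W$, so
\[
\{E_i\cdot1,1\}=\varepsilon(\omega_i)\{1,E'_{i^*}\cdot1\}.
\]
Invariant series can be taken out of the pairing. Moreover $\{1,1\}\neq0$, because $|W|=\{\mu^{-1},1\}=(\ee\mu^{-1})\{1,1\}$. We conclude that $E_i\cdot1=\varepsilon(\omega_i)E'_{i^*}\cdot1$.

The linear map $-w_0$ preserves $A_0$ and the parameters. Conjugation by it turns $E_{i^*}$ for the twist $F'(x)$ into $E_i$ for the twist $F'(-x)$. Taking expectation values and using Lemma~\ref{lem:mod}, we get $\sigma_i=\varepsilon(\omega_i)\sigma_i^\dagger$.
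\end{proof}

\section{Residues and the bilinear form}\label{sec:form}

\subsection{The residue map}

Expand $f\in\CC[y]$ in the basis of Proposition~\ref{prop:free}, and let $\Res(f)\in\CC[\sigma]$ be the coefficient of $\Psi_{B_*}$. Put $D(y)=\det(\partial\sigma_i/\partial y_j)$.

\begin{lemma}\label{lem:res}
There is a constant $C\neq0$ such that, for every regular value $s$ of $\sigma$,
\[
\Res(f)(s)=C\sum_{\sigma(y)=s}\frac{f(y)}{D(y)}.
\]
\end{lemma}
\begin{proof}
The sum is the global Grothendieck residue of a finite map. It is a polynomial in $s$ and is $\CC[\sigma]$-linear in $f$ \cite{CDS}. By (A2), $\sum_i\deg\sigma_i-\sum_jd_j=\ell(B_*)$.

The top-degree components of the $\sigma_i$ also define a finite map, by Proposition~\ref{prop:free}. Take $s$ generic, rescale $s_i$ by $R^{\deg\sigma_i}$ and $y_j$ by $R^{d_j}$, and let $R\to\infty$. The rescaled solutions tend to the simple solutions of the top-degree system. Hence the sum is $O(R^{\deg f-\ell(B_*)})$.

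It follows that the sum vanishes for $f=\Psi_B$ with $B\neq B_*$ in the box, and is constant for $f=\Psi_{B_*}$. This constant is nonzero, since the sum equals $N$ for $f=D$.
\end{proof}

\subsection{The bilinear form on $\cA$}

Define a $\CC$-bilinear form $\cA\times\cA\to\CC[X]$ by
\[
(A,B)=\begin{cases}\sgn(B)\,q^\lambda, & \text{if $A=\lambda-B$ with $\lambda\in X$},\\ 0, & \text{otherwise}.\end{cases}
\]

\begin{proposition}\label{prop:form}
For all $f,f'\in\CC[y]$, we have
\[
\bigl(\Theta(f),\Theta(f')\bigr)=\bigl(\Theta(ff'^{\,\dagger}),\mm\bigr).
\]
\end{proposition}
\begin{proof}
We first record that
\begin{equation}\label{eq:adj}
\begin{gathered}
(q^\lambda A,B)=q^\lambda(A,B),\qquad (A,q^\lambda B)=\varepsilon(\lambda)q^\lambda(A,B),\\
(LA,B)=(A,(-L-c)B).
\end{gathered}
\end{equation}
The first line follows from (A3). In the second, the off-diagonal terms agree because $k(A,\lambda-B)=k(B,\lambda-A)$ and adjacent alcoves have opposite signs. The diagonal terms agree because, by \eqref{eq:rates}, the total rates out of $B$ and out of $\lambda-B$ add up to $c$.

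Put $\beta(f,f')=(\Theta(f),\Theta(f'^{\,\dagger}))$. All exponents of $p_i$ lie in $\omega_i+Q^\vee$. So \eqref{eq:Theta}, \eqref{eq:adj} and Proposition~\ref{prop:dagger} give
\[
\beta(y_1f,f')=\beta(f,y_1f'),\qquad
\beta(\sigma_if,f')=p_i\,\beta(f,f')=\beta(f,\sigma_if').
\]
By Theorem~\ref{thm:main}(2), there is a nonzero $d\in\CC[\sigma]$ with $df'\in\CC[\sigma,y_1]$. Then
\[
d(p)\,\beta(f,f')=\beta(f,df')=\beta(dff',1)=d(p)\,\beta(ff',1).
\]
By Lemma~\ref{lem:p} we may cancel $d(p)$. Replacing $f'$ by $f'^{\,\dagger}$ gives the result.
\end{proof}

\section{Finite-time formulas}\label{sec:formulas}

\subsection{Formula I: transition probabilities}

Suppose that the process is totally asymmetric. We extend $\Psi_A$ to all alcoves, with values in $\CC[y][\sigma_1^{-1},\dots,\sigma_r^{-1}]$, by the rule $\Psi_{A+\omega_i}=\sigma_i\Psi_A$. Let $\Gamma=\{|\sigma_1|=\dots=|\sigma_r|=1\}$. This is a compact cycle, oriented by the finite map $\sigma$.

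\begin{theorem}\label{thm:TASEP}
For the totally asymmetric process started at any alcove $A$, and for any alcove $B$, we have
\[
\mathbb{P}(A_\tau=B)=\sgn(-B)\,\frac{C}{(2\pi\sqrt{-1})^r}
\int_\Gamma e^{\tau y_1}\,\Psi_A(y)\,\Psi_{-B}(y^\dagger)\,dy_1\cdots dy_r,
\]
where $C$ is the constant of Lemma~\ref{lem:res}.
\end{theorem}
\begin{proof}
The map $\Theta$ extends to an isomorphism from $\CC[y][\sigma_1^{-1},\dots,\sigma_r^{-1}]$ to $\cA$, with $\Theta(\Psi_A)=A$. Proposition~\ref{prop:form} extends to this ring, since both sides transform in the same way under multiplication by $\sigma_i$.

The coefficient of $B$ in $\Theta(f)$ is $\sgn(-B)$ times the constant term of
\[
(\Theta(f),-B)=\bigl(\Theta(f\Psi_{-B}^\dagger),A_0\bigr).
\]
Here $-B$ denotes the opposite alcove. That constant term is the coefficient of $\Psi_{-A_0}=\Psi_{B_*}/(\sigma_1\cdots\sigma_r)$ in $f\Psi_{-B}^\dagger$. By Cauchy's formula and Lemma~\ref{lem:res}, it equals
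\[
\frac1{(2\pi\sqrt{-1})^r}\int_{|s_i|=1}\Res(f\Psi_{-B}^\dagger)(s)\,ds
=\frac{C}{(2\pi\sqrt{-1})^r}\int_\Gamma f\,\Psi_{-B}^\dagger\,dy .
\]
Now take $f=y_1^k\Psi_A$, so that $\Theta(f)=L^kA$. Multiply by $\tau^k/k!$ and sum over $k$. Both series converge, because the jump rates are bounded and $\Gamma$ is compact.
\end{proof}

\begin{example}
In type $A_1$ we have $\sigma=1+y$ and $\sigma^\dagger=-\sigma$, and the $m$-th alcove has $\Psi=\sigma^m$. The theorem gives the Poisson law $e^{-\tau}\tau^m/m!$. In any type, for $A=A_0$ and $B=\sum_in_i\omega_i-A_0$, the integrand together with its sign reduces to $e^{\tau y_1}\prod_i\sigma_i^{-n_i}$.
\end{example}

\subsection{Formula II: the joint law of the currents}

We return to arbitrary asymmetries. The alcoves $\rho+wA_0$ are dominant, so we may define
\[
\Xi=\sum_{w\in W}\sgn(w)\,\Psi_{\rho+wA_0}.
\]
For $\lambda\in Q^\vee$, the event that $\lambda$ is a vertex of $A_\tau$ is the event $J_\tau=\lambda$. The next formula therefore determines the joint law of all currents.

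\begin{theorem}\label{thm:ASEP}
Start the process from the Mallows distribution $\mm$. For every $q$ such that the solutions of \eqref{eq:Bethe} are simple,
\[
\sum_{\lambda\in X}\mathbb{P}(\lambda\text{ is a vertex of }A_\tau)\,q^\lambda
=\frac{\varepsilon(\rho)\,C}{W(t)}\sum_{\sigma(y)=p(q)}e^{\tau y_1}\,\frac{\Xi(y^\dagger)}{D(y)} .
\]
\end{theorem}

We first evaluate the right-hand side of Proposition~\ref{prop:form}. Put
\[
\mathfrak{a}=\sum_{w\in W}\sgn(w)T_{w\gamma_{-\rho}}\one\in S,\qquad
\mathfrak{b}=\sum_{w\in W}\sgn(w)m_w\in M .
\]
Then $\Psi(\mathfrak a)=\Xi$, and $T_i$ acts on $\mathfrak a$ by $-t_i$ for $i\geq1$. The vectors of $M$ with this property form $\CC[X]\mathfrak b$. Hence $\Theta(\mathfrak a)=\delta\,\mathfrak b$ for a Laurent polynomial $\delta$, whose exponents lie in $\rho+Q^\vee$.

\begin{lemma}\label{lem:whit}
For $f\in\CC[y]$, we have $(\Theta(f),\mm)=W(t)^{-1}\,\delta\cdot\Res(f)(p(q))$.
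\end{lemma}
\begin{proof}
Define a $\CC[X]$-linear functional $\xi$ on $M$ by
\[
\xi(m_u)=W(t)^{-1}\sgn(w)\,t(w)\,q^\lambda,\qquad\text{where }\lambda=u^{-1}(0),\quad A(u)=\lambda-wA_0 .
\]
The formulas defining $M$ give $\xi\circ T_i=-t_i\xi$ for $i\geq1$. As $\pi$ runs over $\Pi$, the point $(\pi u)^{-1}(0)$ runs over the vertices of $A(u)$ in $X$. Hence, for dominant $A(u)$,
\[
(\Theta(\Psi_{A(u)}),\mm)=\sum_{\pi\in\Pi}\xi(T_{\pi u}\mm).
\]

Suppose that $u^{-1}(0)$ has a nontrivial stabilizer in $W$, and let $v$ be the shortest element of $WuW$. Then $s_iv=vs_j$ for some $i,j\geq1$, so $T_i$ fixes $T_v\mm$. This forces $\xi(T_v\mm)=0$, and hence $\xi(T_u\mm)=0$.

By (A2), $(\Theta(\Psi_B),\mm)$ thus vanishes for every $B\neq B_*$ in the box. For $B_*$ it equals $\delta_1=\xi(T_{w_0\gamma_{-\rho}}\mm)$. To find $\delta_1$, we apply $\xi$ to $\Theta(\mathfrak a)=\delta\mathfrak b$. The left side gives $\sgn(w_0)W(t)\delta_1$, and the right side gives $\sgn(w_0)\delta$. So $\delta_1=\delta/W(t)$, and the lemma follows from \eqref{eq:Theta}.
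\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ASEP}]
By the definition of the form, $(A,\mathfrak b)$ is the sum of $q^\lambda$ over the vertices $\lambda\in X$ of $A$. Equation \eqref{eq:adj}, Proposition~\ref{prop:form} and Lemma~\ref{lem:whit} give
\[
\varepsilon(\rho)\,\delta\cdot(\Theta(f),\mathfrak b)=(\Theta(f),\Theta(\Xi))
=W(t)^{-1}\,\delta\cdot\Res(f\Xi^\dagger)(p(q)).
\]
In the totally asymmetric case $\delta=q^\rho$, so $\delta\neq0$ for generic asymmetries. Cancelling it and using Remark~\ref{rem:generic}, we obtain for all asymmetries
\[
(\Theta(f),\mathfrak b)=\varepsilon(\rho)\,W(t)^{-1}\Res(f\Xi^\dagger)(p(q)).
\]
Take $f=y_1^k$, so that $\Theta(f)=L^k\mm$. Apply Lemma~\ref{lem:res}, multiply by $\tau^k/k!$, and sum over $k$.
\end{proof}

\section{On the ring and the segment}\label{sec:examples}

\subsection{Determinantal formulas for the ring}

In type $A_{n-1}$, take $P_j=\sum_ix_i^{j+1}/(j+1)$ and put $U(x)=\exp(\sum_jy_jx^j)$. Every $\omega_k$ is minuscule, so its double coset contains an element of $\Pi$. We have $\ee f=\{f,1\}/\{1,1\}$ in the notation of Section~\ref{sec:dual}. Macdonald's identity $\{1,1\}=W(t)$ \cite{Mac}, applied also to the stabilizer of the coweight, gives
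\begin{equation}\label{eq:typeA}
\genfrac{[}{]}{0pt}{}{n}{k}_t\sigma_k
=\Bigl\langle\sum_{|R|=k}\ \prod_{i\in R}U(x_i)\prod_{i\in R,\,j\notin R}g(x_i-x_j)\Bigr\rangle,
\end{equation}
where $R$ runs over subsets of $\{1,\dots,n\}$. Similarly, writing $q^{\omega_k}=q_1\cdots q_k$ with $q_1\cdots q_n=1$, we get
\[
t^{\binom k2}\genfrac{[}{]}{0pt}{}{n}{k}_tp_k=e_k(q_1,tq_2,\dots,t^{n-1}q_n).
\]

Suppose $t\neq0,1$, and put $Z=e^{hx}$. Let $\Delta$ be the operator $Z^m\mapsto t^{n-1-m}Z^m$ on polynomials of degree less than $n$. Use the values at $Z_i=e^{hx_i}$ as coordinates. The principal minor of $\Delta$ on $R$ is then a ratio of Vandermonde determinants, equal to $t^{\binom k2}\prod_{i\in R,\,j\notin R}g(x_i-x_j)$. So $t^{\binom k2}$ times \eqref{eq:typeA} is the trace of the $k$-th exterior power of $U\Delta$ on $\CC[Z]/(Z-1)^n$. The system \eqref{eq:Bethe} becomes the single identity
\[
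\det(\zeta-U\Delta)=\prod_{i=1}^n(\zeta-t^{i-1}q_i).
\]

Suppose next that $t=0$, and put $z=1-e^{-x}$. Then $g(x_i-x_j)=(1-z_j)/(z_i-z_j)$. Hence \eqref{eq:typeA} is the coefficient of the Schur polynomial $s_{(n-k)^k}(z_1,\dots,z_k)$ in $\prod_{i\leq k}U(x_i)(1-z_i)^{-k}$. This gives the Toeplitz determinant
\[
\sigma_k=\det\bigl(h^{(k)}_{n-k-i+j}\bigr)_{1\leq i,j\leq k},\qquad
\sum_mh_m^{(k)}z^m=\frac{U}{(1-z)^k}.
\]

\subsection{The segment and dual $K$-theoretic $Q$-functions}

In type $C_r$, take $P_j=\sum_ix_i^{2j}$. The twist enters $T_0$ through the series $U(x_1)=e^{-\partial_{\theta^\vee}F}$, which satisfies $U(x)U(-x)=1$. Put $z=1-e^x$ and $\bar z=1-e^{-x}=-z/(1-z)$. Iwao's generating function \cite{Iwao}
\[
\sum_{n\geq0}q_n^{[\beta]}(\mathbf{x})z^n=\prod_i\frac{1-\mathbf{x}_i\bar z}{1-\mathbf{x}_iz}\qquad(\beta=-1)
\]
satisfies the same relation. Equating it with $U$ modulo $x^{2r+1}$ embeds $\CC[y]$ in the space $g\Gamma$ of dual $K$-theoretic $Q$-cancellation property, specialized at $\beta=-1$. The variable $y_1$ is sent to $\mathbf{x}_1+\mathbf{x}_2+\cdots$.

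Thus, for every choice of the five parameters, the polynomials $\Psi_A$ of the open multispecies ASEP form a basis of one and the same subring of $g\Gamma$. On this subring the generator acts as multiplication by the first power sum.

\end{document}
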